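\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\BBE}{\mathbb{E}}
\newcommand{\BBC}{\mathbb{C}}
\newcommand{\BBR}{\mathbb{R}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\risk}{risk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Optimal Operator Norm Shrinkage for General Covariance Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

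\begin{document}
\maketitle

\begin{abstract}
In high dimensions, shrinkage can reduce the operator norm error of the sample covariance matrix.
The best possible reduction has been known for spiked models.
We determine it for a general population spectrum.
For Gaussian data with $p/n\to\gamma\in(0,\infty)$ and a regular population spectrum with limit $H$, the optimal error is the distance $R_\gamma(H)$ from one explicit operator to the functions of another.
A single eigenvalue shrinkage estimator attains this error without knowledge of $H$, and no estimator improves on it over all such spectra, even if it is given the population eigenvalues.
We then remove the regularity assumption and obtain the exact limit of the minimax risk over $\{\|\Sigma\|\le1\}$.
This limit equals $1/2$ precisely when $\gamma\ge1$, and as $\gamma\to0$ it is
$2\gamma^{1/2}-\frac65(9\pi^2/2)^{1/3}\gamma^{5/6}+o(\gamma^{5/6})$.
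We also find the optimal shrinker in closed form for a family of inverse Wishart spectra, and show that harmonic, geometric and other congruence equivariant matrix means are never minimax.
\end{abstract}

\section{Introduction}\label{sec:intro}

The error of a covariance estimate is often measured in operator norm, because this norm controls the error in the variance of every linear combination of the variables at once.
When the dimension $p$ is comparable to the sample size $n$, no estimator of an unstructured covariance matrix $\Sigma$ is uniformly consistent in this norm.
Estimators must then be compared through the constants to which their errors converge.

Lodhia, Levin and Levina \cite{LLL}, building on \cite{Lod}, found that this constant can be lowered in an unexpected way.
If $\Sigma=\Id$ and $p/n\to\gamma<1/2$, the sample covariance $S$ has limiting error $2\sqrt\gamma+\gamma$, while the harmonic mean of two half-sample covariances has error $2\sqrt{\gamma(1-\gamma)}$.
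They showed that the advantage persists when the condition number of $\Sigma$ is small, and that Rao-Blackwellization turns the harmonic mean into a multiple of $S$.
They also asked about the geometric mean and other Fr\'echet means.
Behind these results lies a more basic question.
For a general $\Sigma$, how small can the operator norm error be made, and by which estimator?

For losses given by a normalized trace, this question has a well-developed answer.
Ledoit and P\'ech\'e \cite{LP} computed the shrinkage of the sample eigenvalues that is optimal in Frobenius norm for a general population spectrum, and Ledoit and Wolf \cite{LW12} turned it into an estimator.
The theory now covers Stein's loss \cite{LW18} and many related losses \cite{LW21}; see \cite{BBP} for a review and \cite{BDP} for recent work.
In these problems the optimal value of each eigenvalue is found separately, from the average overlap between sample and population eigenvectors.
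The operator norm does not separate in this way, and average overlaps do not determine it.

Less is known in operator norm.
Donoho, Gavish and Johnstone \cite{DGJ} found the optimal shrinker when $\Sigma$ is the identity plus a perturbation of fixed rank, where the error reduces to finitely many $2\times2$ blocks.
Donoho and Ghorbani \cite{DG} treated the condition number loss in the same model.
Outside that model, there are sharp results on the error of $S$ itself \cite{KL,Han,BCSvH,Sto}, and minimax rates up to unspecified constants \cite{MW,CRZ}.
To our knowledge, neither the optimal error for a general spectrum nor the sharp minimax risk over $\{\|\Sigma\|\le1\}$ has been determined.

In this paper we determine both, for Gaussian data and every $\gamma\in(0,\infty)$.
We identify the optimal limiting error $R_\gamma(H)$ for a regular population spectrum $H$, and construct one estimator that attains it for all such $H$.
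We then treat arbitrary bounded $\Sigma$, which may be singular or have any number of spikes, and show that the minimax risk converges to $\sup_HR_\gamma(H)$.
For small $\gamma$ the best worst-case improvement on $S$ is of order $\gamma^{5/6}$, and we find its constant.
The improvement available from the harmonic mean is only of order $\gamma$.

The limit of the error of any fixed continuous shrinker comes from strong asymptotic freeness \cite{HT,FSW}.
The main difficulty is the lower bound, since an arbitrary estimator need not be a fixed continuous function of $S$, and the operator norm is sensitive to a single eigenvalue.
We show that adding a little noise to the data makes every equivariant estimator close to such a function.
Our explicit results rest on a family of states whose spectral measures can be computed exactly.
The constant in front of $\gamma^{5/6}$ comes from minimizing Voiculescu's free Fisher information \cite{Voi}, much as classical Fisher information governs the second-order minimax risk for a bounded normal mean \cite{Levit,Bickel}.

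Section~\ref{sec:setup} introduces the model and its limit.
Section~\ref{sec:optimal} treats regular spectra, and Section~\ref{sec:minimax} treats arbitrary covariance matrices, the minimax risk and matrix means.
Section~\ref{sec:explicit} evaluates the optimal risk explicitly.
Section~\ref{sec:discussion} discusses what remains open.

\section{Problem Setup}\label{sec:setup}

We write $\|\cdot\|$ for the operator norm, $\preceq$ for the positive semidefinite order and $d$ for the L\'evy distance.
The empirical spectral distribution of a symmetric matrix $M$ is $H_M$.
Throughout, $n=n(p)$ satisfies $p/n\to\gamma\in(0,\infty)$, and $q=\sqrt\gamma$.

\begin{definition}[Observation Model]
We observe a $p\times n$ matrix $X$ with independent $N(0,\Sigma)$ columns, and set $S=XX^\top/n$.
For an estimator $\delta$, possibly randomized, let
\[
\risk(\delta;\Sigma)=\BBE\|\delta(X)-\Sigma\|,\qquad
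B(\Sigma)=\inf_\delta\sup_{O\in O(p)}\risk(\delta;O\Sigma O^\top).
\]
\end{definition}

Thus $B(\Sigma)$ is the best risk available to someone who is told all the eigenvalues of $\Sigma$.
The limit of the pair $(\Sigma,S)$ is described by the following standard construction from free probability.

\begin{definition}[Limit Model]\label{def:limit}
Let $H$ be a compactly supported probability measure on $[0,\infty)$.
On $\bigoplus_{j\ge1}L^2(H^{\otimes j})$, let $\sigma$ be multiplication by the first variable, and let $\ell$ be the isometry $(\ell\Psi)(x_0,\dots,x_j)=\Psi(x_1,\dots,x_j)$.
Define
\[
s=\sigma^{1/2}(1+q\ell)(1+q\ell^*)\sigma^{1/2},\qquad
R_\gamma(H)=\inf_{f}\|f(s)-\sigma\|,
\]
where the infimum is over real continuous functions, or equivalently over real polynomials.
\end{definition}

The adjoint $\ell^*$ annihilates the first summand and integrates out the first variable on the others.
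In particular $\ell^*g(\sigma)\ell=\int g\,dH$.

Let $\mu=\mu_{\gamma,H}$ be the limiting spectral distribution of $S$ given by the Mar\v{c}enko-Pastur theorem.
Let $m(y)=\int(x-y)^{-1}\underline\mu(dx)$, where $\underline\mu=\gamma\mu+(1-\gamma)\delta_0$.
For $y$ in the upper half-plane $\BBC^+$, the point $\omega=\omega(y)=-1/m(y)$ lies in $\BBC^+$ and satisfies \cite{SC}
\begin{equation}\label{eq:mp}
y=\psi(\omega):=\omega+\gamma\int\frac{x\omega}{\omega-x}\,dH(x),
\qquad
\gamma\int\frac{x^2\,dH(x)}{|\omega-x|^2}=1-\frac{\Im y}{\Im\omega}<1 .
\end{equation}
The second identity is the imaginary part of the first.

We say that $\Sigma_p\to H$ \emph{strongly} if $H_{\Sigma_p}\to H$ weakly and $\max_i\dist(\lambda_i(\Sigma_p),\supp H)\to0$.
An example is the diagonal matrix $Q_p(H)$ whose entries are the quantiles of $H$ at the levels $(i-\frac12)/p$.
The next result follows from \cite{FSW}, as explained in Appendix~\ref{sec:strong}.

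\begin{proposition}\label{prop:strong}
Suppose $\Sigma_p\to H$ strongly, possibly along a subsequence.
Then $H_S\to\mu$ and $\max_i\dist(\lambda_i(S),\supp\mu)\to0$ in probability.
If $\cG$ is a set of continuous functions on $[0,\infty)$ that is compact for locally uniform convergence, then
\[
\sup_{f\in\cG}\Big|\|f(S)-\Sigma_p\|-\|f(s)-\sigma\|\Big|\to0
\]
in probability.
The convergence also holds in $L^1$ if $\cG$ consists of polynomials with bounded degrees and coefficients.
\end{proposition}

\begin{definition}[Regular Spectrum]
For an integer $k\ge1$, let $\cH_k$ be the set of probability measures $H$ on $[1/k,k]$ such that
\[
H([x-r,x+r])\ge r^{2-1/k}/k\qquad\text{for all }x\in\supp H,\ 0<r\le1 .
\]
We call $H$ \emph{regular} if it belongs to some $\cH_k$.
A sequence $\Sigma_p$ is \emph{regular with limit $H$} if $H_{\Sigma_p}\to H$ and there is one $k$ with $H_{\Sigma_p}\in\cH_k$ for all $p$.
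\end{definition}

The sets $\cH_k$ increase with $k$.
Regular measures include all finite mixtures of atoms and densities on compact intervals in $(0,\infty)$, provided that the densities are bounded below apart from square root decay at the endpoints.

Suppose $H_j\in\cH_k$, $H_j\to H$, and $x_j\in\supp H_j$ converges to $x$.
Then the defining bound passes to $H$ at the point $x$, so $x\in\supp H$.
Every point of $\supp H$ arises in this way.
Hence $\cH_k$ is weakly compact, and supports converge along convergent sequences in $\cH_k$.
In particular, a regular sequence converges strongly and its limit is regular.

\section{Optimal Operator Norm Shrinkage}\label{sec:optimal}

Our first result says that $R_\gamma(H)$ is the optimal error and that it can be attained adaptively.

\begin{theorem}\label{thm:main}
There is an estimator $\hat\Sigma=\hat f(S)$ such that the following hold for every regular sequence $\Sigma_p$ with limit $H$.
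\begin{enumerate}
\item[(i)] $\limsup_p\risk(\hat\Sigma;\Sigma_p)\le R_\gamma(H)$.
\item[(ii)] There are $t_p\to0$ such that the regular sequence $\Sigma_p+t_p\Id$, whose limit is also $H$, satisfies $B(\Sigma_p+t_p\Id)\to R_\gamma(H)$.
\end{enumerate}
\end{theorem}

The estimator chooses its shrinker on simulated data.
Let $\cF_k$ be the set of polynomials of degree at most $k$ with coefficients in $[-k,k]$.
For a given $k$, proceed as follows.
\begin{enumerate}
\item Choose $\hat H\in\cH_k$ that minimizes $d(\mu_{p/n,\hat H},H_S)$ to within $1/p$.
\item Put $\Sigma^\circ=Q_p(\hat H)$, and let $S^\circ$ be the sample covariance of $n$ new $N(0,\Sigma^\circ)$ vectors.
\item Choose $\hat f\in\cF_k$ that minimizes $\|f(S^\circ)-\Sigma^\circ\|$, and return $\hat f(S)$.
\end{enumerate}
The first step is spectrum estimation in the manner of \cite{EK,LW12}.
The third is a semidefinite program for $k+1$ coefficients.
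We will let $k$ grow slowly with $p$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Define
\[
\Delta_{p,k}=\sup_{\Sigma:\,H_\Sigma\in\cH_k}\BBE\sup_{f\in\cF_k}\Big|\|f(S)-\Sigma\|-\|f(S^\circ)-\Sigma^\circ\|\Big| .
\]
We claim that $\Delta_{p,k}\to0$ for fixed $k$.
By compactness it suffices to consider a subsequence of matrices $\Sigma_p$ with $H_{\Sigma_p}\in\cH_k$ and $H_{\Sigma_p}\to H\in\cH_k$.

The $j$th moment of $\mu_{\gamma,H}$ is the $j$th moment of $H$ plus a polynomial in $\gamma$ and the lower moments of $H$.
So $\mu_{\gamma,H}$ is jointly continuous, and injective in $H\in\cH_k$.
Since $H_S\to\mu_{\gamma,H}$, it follows that $\hat H\to H$ in probability.
Along a further subsequence this holds almost surely, and then $\Sigma^\circ\to H$ strongly.
Apply Proposition~\ref{prop:strong} to $(\Sigma_p,S)$, and conditionally on $X$ to $(\Sigma^\circ,S^\circ)$.
Both losses converge to $\|f(s)-\sigma\|$, uniformly over $\cF_k$ and in $L^1$.
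This proves the claim.

Choose $k_p\to\infty$ so slowly that $\Delta_{p,k_p}\to0$, and let $\hat\Sigma$ be the estimator with $k=k_p$.
The choice of $k_p$ depends only on the sequence $n(p)$.
Fix a regular sequence and a polynomial $f$.
For large $p$ we have $H_{\Sigma_p}\in\cH_{k_p}$ and $f\in\cF_{k_p}$, so
\[
\risk(\hat\Sigma;\Sigma_p)\le\BBE\|f(S^\circ)-\Sigma^\circ\|+\Delta_{p,k_p}
\le\BBE\|f(S)-\Sigma_p\|+2\Delta_{p,k_p}.
\]
The right side converges to $\|f(s)-\sigma\|$.
Take the infimum over $f$.
\end{proof}

The argument is also valid along subsequences of $p$.
For the lower bound we must compare an arbitrary estimator with a continuous shrinker.

\begin{proposition}\label{prop:lower}
If $H$ is regular and $\Sigma_p\to H$ strongly, then $\liminf_pB(\Sigma_p+t\Id)\ge R_\gamma(H)$ for every $t>0$.
\end{proposition}

\begin{proof}
Fix $b\ge\sup_p\|\Sigma_p\|+t$.
Let $\delta$ be any estimator, and let $\beta_p$ be its largest risk over the matrices $O(\Sigma_p+t\Id)O^\top$.

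\emph{Step 1: smoothing.}
Replace $\delta$ by zero whenever $\|\delta\|>2b$.
Then take its symmetric part and its conditional mean given $X$, and average $O^\top\delta(OXV)O$ over Haar distributed $O\in O(p)$ and $V\in O(n)$.
None of these operations increases the largest risk.
So we may assume that $\delta$ is symmetric and not randomized, that $\|\delta\|\le2b$, and that $\delta(OXV)=O\delta(X)O^\top$.

Let $Z$ be a $p\times n$ matrix of independent standard normals and put
\[
F(X)=\BBE_Z\,\delta(X+\sqrt t\,Z).
\]
From now on $X$ has covariance $\Sigma_p$, so that $X+\sqrt t\,Z$ has covariance $\Sigma_p+t\Id$.
By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\BBE\|F(X)-t\Id-\Sigma_p\|\le\beta_p .
\end{equation}
The map $F$ is smooth and has the same equivariance as $\delta$.
If an orthogonal $O$ commutes with $S$, then $OX=XV$ for some orthogonal $V$, so $O$ commutes with $F(X)$.
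Hence $F(X)$ is a function of $S$.
We can therefore write
\[
X=\sqrt n\sum_{i=1}^pa_iu_iv_i^\top,\qquad F(X)=\sum_{i=1}^pd_iu_iu_i^\top,
\]
where the first formula is a singular value decomposition and $d_i=d_j$ whenever $a_i=a_j$.
If $p>n$, we take $u_1,\dots,u_p$ to be an orthonormal basis and set $a_i=0$, $v_i=0$ for $i>n$.

\emph{Step 2: divided differences.}
For $i\ne j$, let $A=u_iu_j^\top-u_ju_i^\top$ and $A'=v_iv_j^\top-v_jv_i^\top$.
Then
\[
AX-XA'=\sqrt n\,(a_j-a_i)E_{ij},\qquad E_{ij}=u_iv_j^\top+u_jv_i^\top .
\]
Differentiate the identity $F(e^{\theta A}Xe^{-\theta A'})=e^{\theta A}F(X)e^{-\theta A}$ at $\theta=0$, and take the $(u_i,u_j)$ entry.
The derivative of $F$ in a direction $E$ is $t^{-1/2}\BBE_Z[\delta(X+\sqrt t\,Z)\langle Z,E\rangle]$, so
\[
d_j-d_i=\sqrt{n/t}\,(a_j-a_i)\,\BBE_Z\big[u_i^\top\delta(X+\sqrt t\,Z)u_j\,\langle Z,E_{ij}\rangle\big].
\]
The variance of $\langle Z,E_{ij}\rangle$ is at most $2$, and $\sum_j(u_i^\top\delta u_j)^2\le4b^2$.
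The Cauchy-Schwarz inequality gives, for every $i$,
\begin{equation}\label{eq:divided}
\sum_{j:\,a_j\ne a_i}\frac{(d_i-d_j)^2}{(a_i-a_j)^2}\le\frac{8b^2n}{t}.
\end{equation}

\emph{Step 3: approximation by a continuous shrinker.}
For $\varepsilon>0$, set
\[
w_j(a)=\frac1{(a-a_j)^2+\varepsilon^2},\qquad g_X(a)=\frac{\sum_jw_j(a)d_j}{\sum_jw_j(a)} .
\]
Since $|w_j'|\le w_j/\varepsilon$, we have $|g_X|\le2b$ and $|g_X'|\le4b/\varepsilon$.
Thus $f_X(y)=g_X(\sqrt y)-t$ lies in a fixed compact set of continuous functions.
Proposition~\ref{prop:strong} gives $\|f_X(S)-\Sigma_p\|\ge R_\gamma(H)-o_P(1)$.

By \eqref{eq:divided} and Jensen's inequality,
\[
\|F(X)-t\Id-f_X(S)\|^2=\max_i\,(d_i-g_X(a_i))^2\le\frac{8b^2n/t}{\min_i\sum_jw_j(a_i)} .
\]
Let $\nu$ be the image of $\mu$ under the square root, and put
\[
I_\varepsilon=\min_{a\in\supp\nu}\int\frac{\nu(da')}{(a-a')^2+\varepsilon^2}.
\]
By Proposition~\ref{prop:strong}, $\min_ip^{-1}\sum_jw_j(a_i)\ge I_\varepsilon-o_P(1)$.
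Combining these estimates with \eqref{eq:jensen} yields
\[
\liminf_p\beta_p\ge R_\gamma(H)-\Big(\frac{8b^2}{t\gamma I_\varepsilon}\Big)^{1/2}.
\]
By Lemma~\ref{lem:thick} in the Appendix, the integral defining $I_\varepsilon$ increases to infinity at every $a\in\supp\nu$ as $\varepsilon\downarrow0$.
It is continuous in $a$, so $I_\varepsilon\to\infty$ by Dini's argument.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By Proposition~\ref{prop:lower}, $\liminf_pB(\Sigma_p+t_p\Id)\ge R_\gamma(H)$ if $t_p\to0$ slowly enough.
Part (i), applied to rotations of $\Sigma_p+t_p\Id$, gives the reverse bound.
\end{proof}

\begin{remark}
The shift can be omitted for almost every spectrum, in the following sense.
Let $H_t$ be $H$ shifted by $t$.
For $0\le t'<t$, Proposition~\ref{prop:lower} and part (i) place all limit points of $B(\Sigma_p+t\Id)$ between $R_\gamma(H_{t'})$ and $R_\gamma(H_t)$.
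So $R_\gamma(H_t)$ is nondecreasing in $t$, and $B(\Sigma_p+t\Id)\to R_\gamma(H_t)$ for all but countably many $t>0$.
\end{remark}

\section{Arbitrary Covariance Matrices and the Minimax Risk}\label{sec:minimax}

Theorem~\ref{thm:main} needs some restriction on outlying eigenvalues.
For $\theta<\sqrt\gamma$ and a uniformly random unit vector $v$, the models $\Id$ and $\Id+\theta vv^\top$ are contiguous \cite{OMH}.
An estimator that is consistent at $\Id$ therefore has error close to $\theta$ in the second model, where the constant $(1+\theta/2)\Id$ has error $\theta/2$.

We now assume only that $0\preceq\Sigma\preceq\Id$, so that the estimator must guard against eigenvalues it cannot detect.
For a probability measure $H$ on $[0,1]$, define
\[
R^{\eta}_\gamma(H)=\sup\{R_\gamma(H'):H'\text{ regular},\ \supp H'\subset(0,1],\ d(H,H')\le\eta\},
\qquad
\overline R_\gamma(H)=\lim_{\eta\downarrow0}R^\eta_\gamma(H).
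\]
These numbers are at most $1/2$, as the choice $f=1/2$ shows.

\begin{theorem}\label{thm:arbitrary}
There is an estimator $\tilde\Sigma$ such that $\limsup_p\risk(\tilde\Sigma;\Sigma_p)\le\overline R_\gamma(H)$ for every sequence with $0\preceq\Sigma_p\preceq\Id$ and $H_{\Sigma_p}\to H$.
For every $H$ on $[0,1]$ there is such a sequence with $B(\Sigma_p)\to\overline R_\gamma(H)$.
\end{theorem}

\begin{proof}
The idea is to make the spectrum regular by replacing a few variables with synthetic ones.
Let $J$ be a uniformly random subset of $\{1,\dots,p\}$ of size $p-h$, and let $P_J$ be the coordinate projection.
Let $\pi_1$ and $\pi_2$ be the probabilities that $J$ contains a given index and a given pair.
Then $\BBE P_J\Sigma P_J=\pi_2\Sigma+(\pi_1-\pi_2)\diag\Sigma$, and hence
\begin{equation}\label{eq:subset}
\|\Sigma-\BBE P_J\Sigma P_J\|\le1-\pi_2\le2h/p\qquad\text{for }0\preceq\Sigma\preceq\Id .
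\end{equation}

Fix $\eta\in(0,1/4)$, take $p$ large and let $h=\lceil\eta p\rceil$.
Replace the rows of $X$ outside $J$ by independent Gaussian rows with variances $0,\frac1{h-1},\dots,1$.
Add independent $N(0,\eta)$ noise to all entries and divide by $\sqrt{1+\eta}$.
Given $J$, the new data are Gaussian, with a covariance $\Sigma'$ whose spectrum lies in $[\eta/(1+\eta),1]$ and contains an equally spaced grid of $h$ points spanning this interval.

Each eigenvalue of $\Sigma'$ has at least $r(h-1)/4$ eigenvalues, counting itself, within distance $r\le1$.
Thus $H_{\Sigma'}\in\cH_k$ for $k=\lceil8/\eta\rceil$.
Eigenvalue interlacing gives $d(H_{\Sigma'},H_\Sigma)\le\eta+h/p\le3\eta$.

For all large $p$, uniformly over $\Sigma'\preceq\Id$ with $H_{\Sigma'}\in\cH_k$,
\[
\risk(\hat\Sigma;\Sigma')\le R_\gamma^\eta(H_{\Sigma'})+\eta .
\]
Indeed, a sequence of violations would have a regular subsequence, contradicting Theorem~\ref{thm:main}(i).
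Apply $\hat\Sigma$ to the new data, and let $\tilde\Sigma_\eta$ be the conditional mean of $P_J\{(1+\eta)\hat\Sigma-\eta\Id\}P_J$ given $X$.
By \eqref{eq:subset}, for all large $p$ and all $0\preceq\Sigma\preceq\Id$,
\begin{equation}\label{eq:uniform}
\risk(\tilde\Sigma_\eta;\Sigma)\le(1+\eta)\big\{R_\gamma^{4\eta}(H_\Sigma)+\eta\big\}+4\eta\le R_\gamma^{4\eta}(H_\Sigma)+6\eta .
\end{equation}
Choose $\eta_p\to0$ so slowly that \eqref{eq:uniform} holds with $\eta=\eta_p$ for large $p$, and put $\tilde\Sigma=\tilde\Sigma_{\eta_p}$.
This proves the first claim.

For the second, choose regular $H_j\to H$ supported in $(0,1]$ with $R_\gamma(H_j)\to\overline R_\gamma(H)$.
Apply Proposition~\ref{prop:lower} to $Q_p(H_j)$ with $t=1/j$, and set
\[
\Sigma_p=\frac{Q_p(H_j)+\Id/j}{1+1/j},
\]
where $j=j(p)\to\infty$ slowly.
Then $H_{\Sigma_p}\to H$ and $\liminf_pB(\Sigma_p)\ge\overline R_\gamma(H)$.
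The first claim gives the matching upper bound.
\end{proof}

\begin{theorem}\label{thm:minimax}
The minimax risk $M(p,n)=\inf_\delta\sup_{0\preceq\Sigma\preceq\Id}\risk(\delta;\Sigma)$ converges to
\[
\fM(\gamma):=\sup\{R_\gamma(H):H\text{ regular},\ \supp H\subset(0,1]\},
\]
and $\tilde\Sigma$ is asymptotically minimax.
Moreover, $\fM(\gamma)=1/2$ for $\gamma\ge1$, while $\fM(\gamma)\le2\sqrt\gamma/(1+\sqrt\gamma)^2<1/2$ for $\gamma<1$.
\end{theorem}

\begin{proof}
The upper bound on $M(p,n)$ is \eqref{eq:uniform}.
For regular $H$ supported in $(0,1]$, Proposition~\ref{prop:lower} and rescaling give $\liminf M(p,n)\ge R_\gamma(H)/(1+t)$ for every $t>0$.
This proves the convergence.

Suppose $p\ge n+2$ and $\Sigma=\Id-vv^\top$ with $\|v\|=1$.
As in Step 1 of Proposition~\ref{prop:lower}, an estimator may be taken to be equivariant.
It then acts as a scalar on $\ker S$.
This kernel contains $v$ and a unit vector orthogonal to $v$, so the loss is at least $1/2$.
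Hence $M(p,n)=1/2$.
Averaging estimates of principal submatrices and using \eqref{eq:subset} gives $M(p+h,n)\le M(p,n)+2h/(p+h)$.
It follows that $\fM(\gamma)=1/2$ for all $\gamma\ge1$, including $\gamma=1$.

For $\gamma<1$ we have $(1-q)^2\sigma\preceq s\preceq(1+q)^2\sigma$.
The shrinker $f(y)=(y+2q)/(1+q)^2$ therefore has error at most $2q/(1+q)^2$.
\end{proof}

We can now compare matrix means with the optimum.
Call an estimator \emph{congruence equivariant} if $\delta(AX)=A\delta(X)A^\top$ for every invertible $A$.
This includes the arithmetic, harmonic, geometric and Karcher means of the covariances of any partition of the sample, whenever they are defined.

\begin{corollary}\label{cor:means}
For $\gamma<1$, every congruence equivariant estimator satisfies
\[
\liminf_p\risk(\delta;\Id)\ge\frac{2\sqrt\gamma}{1+\gamma}>\fM(\gamma).
\]
\end{corollary}

\begin{proof}
We extend the Rao-Blackwell argument of \cite{LLL}.
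Write $X=\sqrt n\,S^{1/2}V$, where $V$ is uniform on the matrices with orthonormal rows and is independent of $S$.
Then $\delta(X)=S^{1/2}\delta(\sqrt n\,V)S^{1/2}$.
If the risk is finite, $\BBE\,\delta(\sqrt n\,V)$ exists and is a scalar by rotation invariance, so $\BBE[\delta\mid S]=c_pS$.
Finally, $\min_c\|cS-\Id\|=(\lambda_1(S)-\lambda_p(S))/(\lambda_1(S)+\lambda_p(S))$, which converges to $2\sqrt\gamma/(1+\gamma)$.
\end{proof}

\section{Explicit Values of the Optimal Risk}\label{sec:explicit}

If two states $\varphi_+$ and $\varphi_-$ agree on all functions of $s$, then $R_\gamma(H)\ge\frac12|\varphi_+(\sigma)-\varphi_-(\sigma)|$.
The next lemma supplies states for which this agreement can be checked.

\begin{lemma}\label{lem:states}
Let $\supp H\subset(0,\infty)$ and let $z$ be a real function with $\int z^2\,dH=1$.
Put $N=\int z(x)^2x^{-1}\,dH$ and $c=\int z\,dH$.
There is a state $\varphi_z$ with $\varphi_z(\sigma)=1/N$ and $\varphi_z(s)=(1+qc)^2/N$ such that, for $y\in\BBC^+$ and $\omega=\omega(y)$,
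\begin{equation}\label{eq:states}
T_z(y):=\varphi_z\Big(\frac{s}{y-s}\Big)
=\frac{(1+qc)^2}{N}\int\frac{z(x)^2\,dH}{\omega-x}\;\Big(1-q\int\frac{xz(x)\,dH}{\omega-x}\Big)^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
For $0<\kappa<1$, let $\Psi$ be the unit vector proportional to $\sum_{j\ge1}\kappa^jz^{\otimes j}$.
For bounded $g$,
\[
\ell^*g(\sigma)\Psi=\kappa\Big(\int gz\,dH\Big)\Psi,\qquad\langle\Psi,g(\sigma)\Psi\rangle=\int gz^2\,dH .
\]
Write $s=YY^*$ with $Y=\sigma^{1/2}(1+q\ell)$.
The unit vector $\Theta=N^{-1/2}\sigma^{-1/2}\Psi$ satisfies $\langle\Theta,\sigma\Theta\rangle=1/N$ and $Y^*\Theta=N^{-1/2}(1+q\kappa c)\Psi$.
Also, $s(y-s)^{-1}=Y(y-Y^*Y)^{-1}Y^*$.

Let $A=q(\omega-\sigma)^{-1}\sigma\ell$ and $A'=q\ell^*\sigma(\omega-\sigma)^{-1}$.
Expanding the product and using \eqref{eq:mp} gives
\[
y-Y^*Y=(1-A')(\omega-\sigma)(1-A),\qquad\|A\|=\|A'\|<1 .
\]
The vector $\Psi$ is an eigenvector of $A'$ with eigenvalue $\kappa b$, and of $A^*$ with eigenvalue $\kappa\bar b$, where $b=q\int xz(x)(\omega-x)^{-1}dH$.
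Here $|b|<1$ by \eqref{eq:mp}.
Hence
\[
\langle\Psi,(y-Y^*Y)^{-1}\Psi\rangle=(1-\kappa b)^{-2}\int\frac{z(x)^2\,dH}{\omega-x}.
\]
Take $\varphi_z$ to be a weak-$*$ limit point of the vector states of $\Theta$ as $\kappa\uparrow1$.
\end{proof}

Our first application is to the limiting spectrum of an inverse Wishart matrix,
\[
H^{(r)}(dx)=\frac{(1-r^2)\sqrt{(x_+-x)(x-x_-)}}{2\pi r^2x^2}\,\mathbf 1_{[x_-,x_+]}(x)\,dx,\qquad x_\pm=(1\pm r)^2 .
\]
Define $\beta\in(0,\pi/2)$ by $r\tan\beta=\sqrt{\gamma(1-r^2)}$.
For this spectrum the optimal shrinker in Frobenius norm is known to be affine, with slope $\cos^2\beta$ \cite{BBP}.
In operator norm an affine shrinker is again optimal, but with a strictly smaller slope.

\begin{theorem}\label{thm:invwishart}
Let $0<r\le1/2$ and $\gamma<1$.
Let $t\in(0,1)$ solve $t=r(1-2t^2)\cos\beta$.
Then
\[
R_\gamma(H^{(r)})=2r\sin\beta\,\sqrt{1-t^2}\,(1+rt\cos\beta),
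\]
and the infimum is attained by an affine function with slope
\[
\alpha=(1-\Delta)\cos^2\beta,\qquad\Delta=\frac{2rt\sin^2\beta}{\cos\beta+rt}.
\]
\end{theorem}

\begin{proof}
Write $x=1+r^2+2r\cos\theta$ and $D_\eta(x)=1+\eta^2-2\eta\cos\theta$, so that $x=D_{-r}(x)$.
Then $dH^{(r)}=(1-r^2)x^{-2}\frac2\pi\sin^2\theta\,d\theta$ on $[0,\pi]$.
Expansion in Chebyshev polynomials of the second kind gives, for $\eta_i$ in the open unit disc,
\begin{equation}\label{eq:cheb}
\frac2\pi\int_0^\pi\frac{\sin^2\theta\,d\theta}{D_{\eta_1}D_{\eta_2}D_{\eta_3}}=\prod_{i<j}\frac1{1-\eta_i\eta_j}.
\end{equation}

\emph{Lower bound.}
For an angle $\chi$ with $\cos\chi\ne0$, take $z(x)=x\cos\chi/\{\sqrt{1-r^2}\,D_{\sin\chi}(x)\}$.
Write $\omega=1+r^2+r(\zeta+1/\zeta)$ with $|\zeta|<1$, so that $\omega-x=(r/\zeta)D_\zeta(x)$.
By \eqref{eq:cheb}, $\int z^2\,dH^{(r)}=1$, and Lemma~\ref{lem:states} gives
\[
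\varphi_z(\sigma)=(1+r\sin\chi)^2,\qquad
T_z=\frac{b^2\zeta/r}{\{1-\zeta(b-1)/r\}^2},\qquad
b=1+\frac{r\sin(\chi+\beta)}{\cos\beta}.
\]
The function $T_z$ determines the distribution of $s$ under $\varphi_z$, and it depends on $\chi$ only through $b$.
So the states with $\chi=\vartheta-\beta$ and $\chi=\pi-\vartheta-\beta$ agree on functions of $s$.
With $a_\pm=1+r\sin(\vartheta\pm\beta)$, we obtain
\[
R_\gamma(H^{(r)})\ge\tfrac12(a_+^2-a_-^2)=2r\sin\beta\cos\vartheta\,(1+r\cos\beta\sin\vartheta).
\]
By continuity this holds for all $\vartheta$.
We now fix $\vartheta=\arcsin t$, where the right side is maximal.

\emph{Upper bound.}
For a unit vector $\Theta$, put $a=\|\sigma^{1/2}\Theta\|=1+r\eta$ and $b=\|s^{1/2}\Theta\|$.
Here $|\eta|<1$, since $H^{(r)}$ has no atoms.
By the Cauchy-Schwarz inequality and \eqref{eq:cheb},
\[
\|\ell^*\sigma^{1/2}\Theta\|^2\le\langle\Theta,D_\eta(\sigma)\Theta\rangle\int\frac{x\,dH^{(r)}}{D_\eta(x)}=(1-\eta^2)a\cdot\frac{1-r^2}{a}.
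\]
Thus $|b-a|\le r\tan\beta\sqrt{1-\eta^2}$.
Equivalently, there is a point $e$ in the unit disc of $\BBR^2$ with
\[
a=1+r\langle e,e_1\rangle,\qquad b=1+\frac{r\langle e,e_2\rangle}{\cos\beta},\qquad e_1=(\sin\beta,\cos\beta),\quad e_2=(0,1).
\]
Therefore $\langle\Theta,(\sigma-\alpha s)\Theta\rangle=g(e)$, where $g=a^2-\alpha b^2$.
The quadratic part of $g$ has matrix $Q=r^2\{e_1e_1^\top-(1-\Delta)e_2e_2^\top\}$.

Let $e_\pm=(\pm\cos\vartheta,\sin\vartheta)$.
At these points $a=a_\pm$, and $b$ has the same value.
Maximality of $\vartheta$ means that $a_+\cos(\vartheta+\beta)=a_-\cos(\vartheta-\beta)$.
Averaging the two sides shows that both equal $\alpha b\cos\vartheta/\cos\beta$.
Consequently
\[
\nabla g(e_\pm)=2\lambda_\pm e_\pm,\qquad\lambda_\pm=\pm\,ra_\pm\sin\beta/\cos\vartheta .
\]
Since $\gamma<1$, we have $r<\cos\beta$ and hence $\Delta\le\sin\beta$.
Using $\|e_1e_1^\top-e_2e_2^\top\|=\sin\beta$, $r\le1/2$, $a_+\ge1$ and $a_-\ge1-r$, we get
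\[
\lambda_-\preceq-r^2\sin\beta\preceq Q\preceq2r^2\sin\beta\preceq\lambda_+ .
\]
So $g(e)-\lambda_+|e|^2$ is concave with a critical point at $e_+$, and $g(e)-\lambda_-|e|^2$ is convex with a critical point at $e_-$.
As $\lambda_-<0<\lambda_+$, this gives $g(e_-)\le g\le g(e_+)$ on the disc.
The spectrum of $\sigma-\alpha s$ thus lies in an interval of length $a_+^2-a_-^2$.
Take the intercept of $f$ to be the midpoint of that interval.
\end{proof}

Our second application is to the minimax risk.

\begin{theorem}\label{thm:fivesixths}
As $\gamma\to0$,
\[
\fM(\gamma)=2\gamma^{1/2}-c_*\gamma^{5/6}+o(\gamma^{5/6}),\qquad c_*=\frac65\Big(\frac{9\pi^2}{2}\Big)^{1/3}\approx4.25 .
\]
\end{theorem}

\begin{proof}
Put $\varepsilon=\gamma^{1/6}$, so that $q=\varepsilon^3$.
We write population eigenvalues as $x=1-\varepsilon^2v$ with $v\ge0$.
The constant arises as
\begin{equation}\label{eq:variational}
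c_*=\min_\rho\int_0^\infty\Big(\frac{4\pi^2}3\rho(v)^3+2v\rho(v)\Big)dv,
\end{equation}
where $\rho$ ranges over probability densities.
To verify this, let $v_*=(9\pi^2/2)^{1/3}$ and $\rho_*(v)=\pi^{-1}\sqrt{(v_*-v)_+/2}$.
Then $\rho_*$ has mass one and minimizes $\frac{4\pi^2}3\rho^3+2(v-v_*)\rho$ pointwise.
The two terms in \eqref{eq:variational} contribute $\frac25v_*$ and $\frac45v_*$.

\emph{Lower bound.}
Let $\rho$ be the probability density proportional to $\rho_*(v)\min(1,\sqrt{v/\eta})$ on $[0,\infty)$, for a fixed $\eta>0$.
It is H\"older continuous on $\BBR$ with compact support.
Let $H$ be the law of $1-\varepsilon^2v$ under $\rho$, which is regular for small $\varepsilon$.
Define
\[
\xi(v)=2\,\mathrm{p.v.}\!\int\frac{\rho(v')}{v-v'}\,dv',\qquad C[g](w)=\int\frac{g(v)\rho(v)}{v-w}\,dv .
\]
By Privalov's theorem, $\xi$ is H\"older continuous, and $C[g]$ is bounded on $\BBC\setminus\BBR$ for every H\"older continuous $g$.
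We use the standard identities \cite{Voi}
\[
\int\xi\rho=0,\qquad C[1]^2=-C[\xi],\qquad\Phi:=\int\xi^2\rho=\frac{4\pi^2}3\int\rho^3 .
\]
Let $\bar v=\int v\rho$, and apply Lemma~\ref{lem:states} to $z_\pm=(\pm1+\varepsilon\xi)/\sqrt{1+\varepsilon^2\Phi}$.
Then $N=1+\varepsilon^2\bar v+O(\varepsilon^3)$ and $c=\pm(1+\varepsilon^2\Phi)^{-1/2}$.
The resulting states satisfy
\begin{equation}\label{eq:gap}
(\varphi_+-\varphi_-)(s-\sigma)=2q\big\{2-\varepsilon^2(\Phi+2\bar v)+O(\varepsilon^3)\big\}.
\end{equation}

Evaluate $C[\cdot]$ at $w=(1-\omega)/\varepsilon^2$.
Uniformly in $y\in\BBC^+$, formula \eqref{eq:states} becomes
\[
\varepsilon^2T_{z_\pm}(y)=\frac{C[1]\pm2\varepsilon C[\xi]+\varepsilon^2C[\xi^2]}{(1+\varepsilon^2\Phi)(1+\varepsilon^2\bar v)\big(1\mp\varepsilon C[1]-\varepsilon^2C[\xi]\big)^2}+O(\varepsilon^3).
\]
In the expansion of the fraction, the terms of order $1$ and $\varepsilon^2$ do not depend on the sign.
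The term of order $\varepsilon$ is $\pm2\varepsilon(C[\xi]+C[1]^2)=0$.
Hence $T_{z_+}-T_{z_-}=O(\varepsilon)$ uniformly.

Let $\nu_\pm$ be the distribution of $s$ under $\varphi_\pm$.
By Stieltjes inversion, the measure $y\,(\nu_+-\nu_-)(dy)$ has a density of size $O(\varepsilon)$.
Since $\|s-\sigma\|\le3q$, the spectrum of $s$ lies within $O(\varepsilon^2)$ of $1$.
So $\nu_+-\nu_-$ has total variation $O(\varepsilon^3)$.

In computing $R_\gamma(H)$ we need only consider $f$ with $\|f(s)-\sigma\|\le3q$.
For such $f$ we have $\|f(s)-s\|\le6q$, so $(\varphi_+-\varphi_-)(f(s)-s)=O(q\varepsilon^3)$.
With \eqref{eq:gap}, this gives
\[
\fM(\gamma)\ge R_\gamma(H)\ge q\big\{2-\varepsilon^2(\Phi+2\bar v)+O(\varepsilon^3)\big\}.
\]
As $\eta\to0$, $\Phi+2\bar v\to c_*$, which proves the lower bound.

\emph{Upper bound.}
Let $\mathcal U$ be the space of real functions $u(v)=\int e^{itv}\hat u(t)\,dt$ with $\int(1+t^2)|\hat u(t)|\,dt<\infty$.
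Write $u^{[1]}(v,v')=(u(v)-u(v'))/(v-v')$, equal to $u'(v)$ on the diagonal.
This function is bounded and continuous.
For $u\in\mathcal U$, $L>0$ and a probability measure $P$ on $[0,\infty)$, define
\[
J_{u,L}(P)=2\int\min(v,L)\,dP+2\iint u^{[1]}\,dP\,dP-\int u^2\,dP .
\]
We claim that if $H$ is any probability measure on $[0,1]$, and $P$ is the corresponding law of $v$, then for small $\varepsilon$
\begin{equation}\label{eq:upper}
R_\gamma(H)\le q\big\{2-\varepsilon^2J_{u,L}(P)+O(\varepsilon^3)\big\}.
\end{equation}
The implied constants here and below depend only on $u$ and $L$.

Let $u_0=u-\int u\,dP$ and take
\[
f(y)=y+q\varepsilon\,u_0\big((1-y)/\varepsilon^2\big).
\]
We regard functions of $v$ as operators by evaluating them at $(1-\sigma)/\varepsilon^2$.
With $W=\sigma^{1/2}(\ell+\ell^*)\sigma^{1/2}$, we have $s=\sigma+qW+O(q^2)$, and so $(1-s)/\varepsilon^2=v-\varepsilon W+O(\varepsilon^4)$.
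Apply Duhamel's formula to each $e^{itv}$ in the Fourier representation of $u$.
The remainder after the linear term is $O(\varepsilon^2)$, and we obtain
\[
q^{-1}(f(s)-\sigma)=\varepsilon u_0+K+K^*+O(\varepsilon^3),
\]
where
\[
(K\Psi)(x_0,x_1,\dots)=k(x_0,x_1)\Psi(x_1,\dots),\qquad
k(x_0,x_1)=\sqrt{x_0x_1}\,\big\{1-\varepsilon^2u^{[1]}(v_0,v_1)\big\}.
\]

For any positive invertible function $Z$ of $v$,
\[
\pm(K+K^*)\preceq Z+K^*Z^{-1}K,
\]
which is the elementary half of Lehner's formula \cite{Lehner}.
The operator $K^*Z^{-1}K$ is multiplication by $\int k(x_0,x)^2Z(v_0)^{-1}\,dH(x_0)$.
For the sign $\pm$, choose
\[
Z=1\mp\varepsilon u_0+\varepsilon^2h,\qquad h(v)=\min(v,L)+2\int u^{[1]}(v_0,v)\,dP(v_0).
\]
Using $x\le1-\varepsilon^2\min(v,L)$ and $\int u_0\,dP=0$, we find
\[
K^*Z^{-1}K\preceq1+\varepsilon^2\Big\{\int\big(u_0^2-h-\min(v,L)\big)\,dP-h\Big\}+O(\varepsilon^3).
\]
Add $Z\pm\varepsilon u_0=1+\varepsilon^2h$, and use $\int u_0^2\,dP\le\int u^2\,dP$.
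This bounds $\pm q^{-1}(f(s)-\sigma)$ by $2-\varepsilon^2J_{u,L}(P)+O(\varepsilon^3)$, proving \eqref{eq:upper}.

Now take any $\gamma_j\to0$ and any measures $H_j$ on $[0,1]$, with rescaled laws $P_j$.
Pass to a subsequence along which $P_j$ converges weakly on $[0,\infty]$ to $P$.
If $P$ has mass at infinity, then $\lim_jJ_{0,L}(P_j)$ is arbitrarily large for large $L$.
Otherwise $J_{u,L}(P_j)\to J_{u,L}(P)$, and $\sup_{u,L}J_{u,L}(P)\ge c_*$ by Lemma~\ref{lem:fisher} and \eqref{eq:variational}.
In both cases \eqref{eq:upper} gives $R_{\gamma_j}(H_j)\le2\gamma_j^{1/2}-(c_*-o(1))\gamma_j^{5/6}$ along the subsequence.
Since the sequences were arbitrary, the upper bound follows.
\end{proof}

\begin{remark}
The proof identifies the hardest spectra for small $\gamma$.
Their eigenvalues lie within $O(\gamma^{1/3})$ of the upper bound $1$, with profile close to $\rho_*$.
A narrower spectrum is easier because shrinkage gains more, and a wider one is easier because the noise is smaller.
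\end{remark}

\section{Discussion}\label{sec:discussion}

Our results give the following picture of Gaussian covariance estimation in operator norm.
\begin{itemize}
\item For a regular spectrum, the optimal error is $R_\gamma(H)$.
Eigenvalue shrinkage attains it, and knowing the population eigenvalues does not improve on it.
\item If only a bound on $\|\Sigma\|$ is known, the data improve the worst-case error of a constant guess precisely when $\gamma<1$.
\item For small $\gamma$, the worst-case error of $S$ can be reduced by $c_*\gamma^{5/6}$ to leading order.
By Corollary~\ref{cor:means}, a congruence equivariant matrix mean reduces it by at most $\gamma+O(\gamma^{3/2})$.
\end{itemize}
The harmonic mean of \cite{LLL} therefore captures nearly all that a congruence equivariant mean can gain for small $\gamma$, but a vanishing fraction of the possible gain.

Several questions remain.
Outside the cases of Section~\ref{sec:explicit}, we describe $R_\gamma(H)$ by a convex minimization and do not have a closed form.
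The tuning sequences $k_p$ and $\eta_p$ come from compactness, so we obtain no rate of convergence and no finite-sample rule for choosing them.
Finally, our proofs assume Gaussian observations, and it would be useful to know for which other distributions the same estimators attain the same error.

\appendix
\section{Technical Results}

The first lemma is proved by the method of Silverstein and Choi \cite{SC}.

\begin{lemma}\label{lem:thick}
Let $H$ be regular, and let $\nu$ be the image of $\mu_{\gamma,H}$ under the square root.
Then $\int(a-a')^{-2}\,\nu(da')=\infty$ for every $a\in\supp\nu$.
\end{lemma}

\begin{proof}
Let $H\in\cH_k$.
The eigenvalues of $S$ are within a factor $k$ of those of a Wishart matrix with identity covariance.
So $0\in\supp\nu$ requires $\gamma\ge1$.
In that case $\int y^{-1}\mu(dy)=\infty$, since the same is true of the Mar\v{c}enko-Pastur law.
This settles $a=0$.

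Now let $y_0=a^2>0$ and suppose that the integral is finite.
Then $I=\int(x-y_0)^{-2}\underline\mu(dx)$ is finite and positive.
As $\eta\downarrow0$, $m(y_0+i\eta)$ converges to a real number $m_0$, and $\Im m(y_0+i\eta)/\eta\to I$.
We have $m_0\ne0$, because $\psi(\omega)\to\infty$ as $\omega\to\infty$.
Hence $\omega(y_0+i\eta)\to\omega_0=-1/m_0$ and $\eta/\Im\omega\to m_0^2/I>0$.
By \eqref{eq:mp} and Fatou's lemma,
\[
\gamma\int\frac{x^2\,dH(x)}{(\omega_0-x)^2}<1 .
\]
If $\omega_0$ were in $\supp H$, this integral would be at least $k^{-3}r^{-1/k}$ for every $0<r\le1$, which is impossible.

Thus $\psi$ is analytic near $\omega_0$, real on the real axis, and satisfies $\psi'(\omega_0)>0$.
Its local inverse agrees with $\omega$ at the points $y_0+i\eta$ for small $\eta$, and hence on a half-disc.
So $m=-1/\omega$ extends analytically across an interval around $y_0$, with real values on that interval.
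This means $y_0\notin\supp\mu$, a contradiction.
\end{proof}

The second lemma is a known property of free Fisher information; see \cite[Chapter 8]{MS}.
We include the short proof because our measures need not have compact support.

\begin{lemma}\label{lem:fisher}
Let $P$ be a probability measure on $\BBR$, and suppose that
\[
\Phi=\sup_{u\in\mathcal U}\Big\{2\iint u^{[1]}\,dP\,dP-\int u^2\,dP\Big\}<\infty .
\]
Then $P$ has a density $\rho$, and $\frac{4\pi^2}3\int\rho^3\le\Phi$.
\end{lemma}

\begin{proof}
By scaling $u$ and applying the Riesz representation theorem, there is a real $\xi$ with $\int\xi^2\,dP\le\Phi$ and $\iint u^{[1]}\,dP\,dP=\int\xi u\,dP$ for all $u\in\mathcal U$.
For $y\in\BBC^+$, the real and imaginary parts of $v\mapsto(y-v)^{-1}$ belong to $\mathcal U$.
So $G(y)=\int(y-v)^{-1}dP$ satisfies $G(y)^2=\int\xi(v)(y-v)^{-1}dP$.

Let $p_\eta$ be the Poisson kernel and $\rho_\eta=p_\eta*P$.
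On the line $\Im y=\eta$, taking imaginary parts gives $2\rho_\eta\Re G=p_\eta*(\xi P)$.
By the Cauchy-Schwarz inequality, $4\rho_\eta(\Re G)^2\le p_\eta*(\xi^2P)$.

The function $G^3$ belongs to the Hardy space $H^1$ of the half-plane above this line, so its integral along the line vanishes.
The imaginary part of that identity reads $3\int\rho_\eta(\Re G)^2=\pi^2\int\rho_\eta^3$.
Therefore $\frac{4\pi^2}3\int\rho_\eta^3\le\Phi$.
Let $\eta\to0$ and use weak compactness in $L^3$.
\end{proof}

\section{Strong Convergence to the Limit Model}\label{sec:strong}

We prove Proposition~\ref{prop:strong}.
Let $\Omega$ be the constant function $1$ in the first summand of the space in Definition~\ref{def:limit}.
Put $\tau=\langle\Omega,\cdot\,\Omega\rangle$ and $w=(1+q\ell)(1+q\ell^*)$.

If $\ell^*\Psi=0$, the vectors $\Psi,\ell\Psi,\ell^2\Psi,\dots$ are orthogonal and have equal norms.
On their span, $w$ acts by the Jacobi matrix with diagonal $(1,1+\gamma,1+\gamma,\dots)$ and off-diagonal entries $q$.
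This is the Jacobi matrix of the Mar\v{c}enko-Pastur law, so $w$ has that law under $\tau$.
It also follows that a $\tau$-centered polynomial in $w$ maps $\ker\ell^*$ into the range of $\ell$.
A centered function of $\sigma$ maps $\Omega$ and the range of $\ell$ into $\ker\ell^*\cap\Omega^\perp$.
Alternating products of centered elements thus send $\Omega$ into $\Omega^\perp$.
Hence $\sigma$ and $w$ are free, and $\tau$ is a trace on the algebra they generate.

The vector $\Omega$ is cyclic for this algebra.
Indeed, if $\Psi$ lies in the $j$th summand, then $w\Psi-q\ell\Psi$ lies in the first $j$ summands, and the vectors $g(\sigma)\ell\Psi$ span a dense subspace of the next one.
So $\tau$ is faithful, and $\|a\|=\lim_j\tau((a^*a)^j)^{1/2j}$ for every element $a$ of the algebra.

We use the following theorem of Fan, Sun and Wang \cite{FSW}, in the form recalled in \cite[Appendix B]{LLL}.
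Let $G$ be an $M\times M$ GOE matrix with off-diagonal variance $1/M$.
Let $Y_1,\dots,Y_k$ be deterministic matrices such that the normalized trace and the norm of every $*$-polynomial in them converge to those of the same polynomial in elements $y_1,\dots,y_k$ of a $C^*$-algebra with a faithful trace.
Then, almost surely, the same holds for $(G,Y_1,\dots,Y_k)$, with $G$ converging to a semicircular element free from the $y_i$.

Take $M=p+n$, $Y_1=\Sigma_p^{1/2}\oplus0$ and $Y_2=0\oplus\Id_n$.
These commuting matrices satisfy the hypothesis because $\Sigma_p\to H$ strongly.
The matrix $(M/n)Y_1GY_2GY_1$ has the law of $S\oplus0$.
Therefore the norm of every polynomial in $(\Sigma_p,S)$ converges in probability.
Because the limiting trace is faithful, the limit is determined by the limiting moments through the formula above.
By the asymptotic freeness of Wishart and deterministic matrices \cite{MS}, those moments are the moments of $(\sigma,s)$.

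Consequently $H_S\to\mu$, and $\|f(S)\|\to\|f(s)\|$ and $\|f(S)-\Sigma_p\|\to\|f(s)-\sigma\|$ for every polynomial $f$.
Uniform approximation extends this to continuous $f$, and the choice $f=\dist(\cdot,\supp\mu)$ excludes outlying eigenvalues.
A finite net gives uniformity over a compact set $\cG$.
Convergence in $L^1$ follows because every moment of $\|S\|$ is bounded in $p$.

\end{document}
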